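\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{ex}[thm]{EXAMPLE}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\mC}{{\mathbb C}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\St}{{\rm St}}
\newcommand{\IMG}{{\rm IMG}}
\newcommand{\Gg}{{\rm Gal}_{\rm geom}(f)}
\newcommand{\Ga}{{\rm Gal}_{\rm arith}(f)}

\begin{document}

\title{A dichotomy for Cantor actions of iterated Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
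We classify, by whether they are stable or wild, the Cantor actions of the profinite iterated monodromy groups of all rational functions in characteristic zero. The action is stable exactly for power maps, Chebyshev polynomials and Latt\`es maps. For every other rational function the group is weakly regular branch and has positive Hausdorff dimension, and in the post-critically finite case the discrete iterated monodromy group is also weakly regular branch. We also show that, for such a function over a number field, the geometric group is regular branch if and only if it has finite index in the arithmetic group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

This paper is about the actions on Cantor sets of the Galois groups of iterates of a rational function. Lukina \cite{Lukina} determined which of these actions are stable and which are wild for quadratic polynomials. Our main result is the classification for all rational functions of all degrees, together with a much stronger conclusion in the wild case. We begin with the background needed to state it.

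\medskip
Let $K$ be a field of characteristic zero, let $f \in K(x)$ have degree $d \geq 2$, and let $t$ be transcendental over $K$. The solutions of $f^n(x)=t$ form the $n$-th level $V_n$ of a $d$-ary rooted tree $T$, whose infinite paths form a Cantor set $\cP_d$. Let $\cK$ be the field generated over $K$ by all vertices of $T$, and let $L$ be the algebraic closure of $K$ in $\cK$. The \emph{geometric} and \emph{arithmetic iterated monodromy groups}
$$\Gg = \Gal(\cK/L(t)) \ \subset \ \Ga = \Gal(\cK/K(t))$$
are closed subgroups of $Aut(T)$, transitive on $\cP_d$. If all critical points of $f$ have finite orbits, then $f$ is \emph{post-critically finite}, and $\Gg$ is the closure of a finitely generated group, the \emph{discrete iterated monodromy group} $\IMG(f)$.

\begin{defn}\label{defn-lqa}
A group $\Gamma \subset Aut(T)$ acts \emph{\bf locally quasi-analytically} if there is $\epsilon>0$ such that, whenever $U \subset \cP_d$ is open of diameter less than $\epsilon$, an element of $\Gamma$ which is trivial on a non-empty open subset of $U$ is trivial on $U$. It acts \emph{\bf quasi-analytically} if this holds for $U = \cP_d$. The action of a closed transitive group is \emph{\bf stable} if it is locally quasi-analytic, and \emph{\bf wild} if it is not.
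\end{defn}

One also says that the \emph{asymptotic discriminant} of the action is stable or wild \cite{HL,Lukina}. The stabilizer of a point of $\cP_d$ is called the \emph{discriminant group}. An element $g$ is \emph{non-Hausdorff} if it fixes a point $\xi$, is not trivial on any neighborhood of $\xi$, and is trivial on non-empty open sets arbitrarily close to $\xi$.

Label the vertices of $T$ by words in an alphabet $X$ of $d$ letters, as in Section \ref{sec-IMG}. For a vertex $v$ and $g \in Aut(T)$, let $v*g$ be the automorphism which acts as $g$ on the subtree $vT$ and trivially elsewhere.

\begin{defn}\label{defn-branch}
A self-similar group $\Gamma \subset Aut(T)$, transitive on each level, is \emph{\bf weakly regular branch} if it has a subgroup $N \neq 1$ with $i*N \subset N$ for all $i \in X$. It is \emph{\bf regular branch} if $N$ can be chosen of finite index.
\end{defn}

Closed regular branch groups are also called groups of \emph{finite type}. If $\St_G(n)$ denotes the kernel of the action of a closed group $G$ on $V_n$, then the \emph{Hausdorff dimension} of $G$ is
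$$\liminf_{n \to \infty} \frac{\log |G : \St_G(n)|}{\log |Aut(T) : \St_{Aut(T)}(n)|}.$$
We call $f$ \emph{exceptional} if it is conjugate over $\overline{K}$ to a power map $x^{\pm d}$, to $\pm T_d$ where $T_d$ is the Chebyshev polynomial, or to a Latt\`es map.

\begin{thm}\label{thm-main}
Let $K$ be a field of characteristic zero, and let $f \in K(x)$ have degree $d \geq 2$. The actions of $\Gg$ and $\Ga$ on $\cP_d$ are both stable if $f$ is exceptional, and both wild otherwise. In more detail:
\begin{enumerate}
\item If $f$ is exceptional, then both groups act quasi-analytically. The group $\Gg$ is virtually abelian, and its discriminant group is cyclic of order $1,2,3,4$ or $6$.
\item If $f$ is not exceptional, then both groups are weakly regular branch, have positive Hausdorff dimension, and contain non-Hausdorff elements. The quotient of $\Gg$ by any non-trivial closed normal subgroup is virtually nilpotent.
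\end{enumerate}
\end{thm}

The first assertion was proved for quadratic polynomials over rings of integers of number fields in \cite[Theorems 1.5 and 1.9]{Lukina}, where the case $d \geq 3$ was left open apart from some families. Part (2) answers \cite[Problem 1.7]{Lukina}, on non-Hausdorff elements in the closure of a wild action, for all the groups considered here. The theorem also gives the following gap.

\begin{cor}\label{cor-gap}
The order of the Galois group of $f^n(x)-t$ over $\overline{K}(t)$ is at most $6d^n$ for all $n \geq 1$ if $f$ is exceptional. Otherwise it is at least $\exp(cd^n)$ for some $c = c(f)>0$ and all $n \geq 1$.
\end{cor}

The lower bound is optimal up to the value of $c$, since $Aut(T)$ induces fewer than $(d!)^{d^n}$ permutations of $V_n$. Branching need not pass from a closed group to a dense subgroup, but our proof applies to the discrete groups as well.

\begin{thm}\label{thm-discrete}
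Let $f \in \mC(x)$ be post-critically finite of degree $d \geq 2$. Then $\IMG(f)$ is weakly regular branch if and only if $f$ is not exceptional.
\end{thm}

The word `weakly' cannot be removed from Theorem \ref{thm-main}, as $x^2-1$ shows \cite{GZ,Pink}. Our last theorem determines when it can be removed.

\begin{thm}\label{thm-branch}
Let $K$ be a finitely generated extension of $\mQ$, and let $f \in K(x)$ be non-exceptional of degree $d \geq 2$.
\begin{enumerate}
\item The group $\Gg$ is regular branch if and only if it has finite index in $\Ga$, that is, if and only if $L/K$ is finite.
\item These conditions hold if every periodic critical point $c$ of $f$ satisfies $f^{-1}(c) = \{c\}$. In particular, they hold if $f$ has no periodic critical point, or if $f$ is a polynomial with no finite periodic critical point.
\end{enumerate}
\end{thm}

The `only if' part of (1) is due to Fari\~na-Asategui \cite[Theorem 2]{FA}. What we add is the converse and part (2).

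\medskip
Earlier results on branching and Hausdorff dimension concern particular classes of maps. The profinite groups were computed by Pink \cite{Pink,Pink2} for quadratic polynomials and post-critically infinite quadratic maps, by Adams and Hyde \cite{AH} for unicritical polynomials, and in \cite{BFHJY} for $-2x^3+3x^2$. Large groups are obtained in \cite{JKMT} under separation hypotheses on the critical orbits, and in \cite{BKN} for polynomials of prime degree with dihedral monodromy. Most recently, Zhu \cite{Zhu} proved that $\Gg$ is of finite type when $f$ is a polynomial all of whose finite critical points have infinite orbits. Theorem \ref{thm-branch}(2) contains the characteristic zero case of that result. Discrete groups were treated in \cite{GZ,BN,Lukina2} for quadratic polynomials, and in \cite{HM} for certain other maps.

Leung and Petsche \cite{LP} showed that exceptional maps give groups of dimension zero. They conjectured the converse for arboreal representations over number fields, where $t$ is replaced by a point of $\mP^1(K)$. Theorem \ref{thm-main} proves this converse for a transcendental base point. We do not prove their conjecture for algebraic base points, and we do not treat positive characteristic.

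One motivation for \cite{Lukina} was the question whether, in a wild action, the elements with a fixed point have Haar measure zero \cite[Problem 1.11]{Lukina}. For arithmetic groups this fails by \cite{Radi1}. For geometric groups of polynomials it holds by \cite{FR}, and it is conjectured there for all non-exceptional rational functions. Example \ref{ex-fpp} disproves that conjecture.

\medskip
The paper is arranged as follows. Section \ref{sec-IMG} contains background, and Section \ref{sec-exc} treats exceptional maps. In Section \ref{sec-genus} we show that the genus of the components of $f^k(x)=f^k(y)$ grows faster than their degree. The Castelnuovo--Severi inequality then implies that the actions on two distant subtrees are independent up to finite index. In Section \ref{sec-rigid} we deduce Theorems \ref{thm-main} and \ref{thm-discrete} from this independence by group theory, without explicit generators. Theorem \ref{thm-branch} is proved in Section \ref{sec-arith} using Frobenius weights, and Section \ref{sec-fpp} contains the example.

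\section{Iterated monodromy groups}\label{sec-IMG}

We write $G = \Gg$. This group is unchanged by extension of $K$, and $f$ is defined over a countable field. So in statements about $G$ alone we may, and do, assume that $K = \mC$. We denote by $C_f$ the set of critical points of $f$, by $P = \bigcup_{n \geq 1} f^n(C_f)$ the post-critical set, and by $\deg_a f$ the local degree at $a$.

\subsection{Self-similarity}\label{subsec-selfsim}
Let $\Omega = \overline{K}\cK$ and $\cG = \Gal(\Omega/K(t))$. Then $G = \Gal(\Omega/\overline{K}(t))$, and $\Ga$ is the image of $\cG$ in $Aut(T)$. Let $x_i$, $i \in X$, be the solutions of $f(x)=t$. Choose a $\overline{K}$-isomorphism $\iota_i$ from $\Omega$ onto the field generated by the subtree rooted at $x_i$, with $\iota_i(t) = x_i$. For a word $v = i_1 \cdots i_n$ put $\iota_v = \iota_{i_1} \circ \cdots \circ \iota_{i_n}$ and $x_v = \iota_v(t)$. This identifies $X^n$ with $V_n$. The \emph{section} of $g \in \cG$ at $v$ is
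$$g|_v = \iota_{g(v)}^{-1} \circ g \circ \iota_v \in \cG,$$
and it satisfies $g(vw) = g(v)\,g|_v(w)$. Since $g$ and $g|_v$ agree on $\overline{K}$, we have
\begin{align}\label{eq-coset} g|_v \in gG. \end{align}

For $\Gamma \subset Aut(T)$ let $\Gamma_v$ be the stabilizer of $v$, and let $\varphi_v$ be the homomorphism $g \mapsto g|_v$ on it. We call $\Gamma$ \emph{self-similar} if it contains all sections of its elements. We call it \emph{recurrent} if, in addition, it is transitive on each level and $\varphi_v(\Gamma_v) = \Gamma$ for all $v$. By Galois theory $G$ and $\Ga$ are recurrent, and $\varphi_v(\cG_v) = \cG$.

\subsection{The discrete group}\label{subsec-discrete}
Let $f \in \mC(x)$ be post-critically finite, and let $\Pi = \pi_1(\mP^1(\mC) \setminus P, t_0)$. Let $\widetilde\Omega \supset \Omega$ be the field of germs at $t_0$ of algebraic functions unramified outside $P$. Analytic continuation maps $\Pi$ onto a dense subgroup of $\Gal(\widetilde\Omega/\mC(t))$, which is the profinite completion of $\Pi$. The image of $\Pi$ in $G$ is $\IMG(f)$.

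We choose $\iota_i$, now defined on all of $\widetilde\Omega$, to be continuation along a path from $t_0$ to $x_i(t_0)$, followed by composition with the germ $x_i$. For $v \in V_n$ the stabilizer $\Pi_v$ is the fundamental group of $\mP^1(\mC) \setminus f^{-n}(P)$. The inclusion of this space in $\mP^1(\mC) \setminus P$ induces a surjection $\psi_v: \Pi_v \to \Pi$, with $\alpha \circ \iota_v = \iota_v \circ \psi_v(\alpha)$. With this labelling $\IMG(f)$ is a recurrent dense subgroup of $G$, see \cite[Chapter 5 and Proposition 6.4.2]{Nekr}.

\subsection{Ramification}\label{subsec-ram}
Let $K = \mC$. The extension $\Omega/\mC(t)$ is ramified exactly over $P$. Given a place of $\Omega$ over $t=p$, we write $z_v \in \mP^1(\mC)$ for the value of $x_v$ at this place. The points $z_{vi}$, $i \in X$, run through $f^{-1}(z_v)$, each point $a$ occurring $\deg_a f$ times.

Let $Q$ be the set of points $q \in P$ with infinite orbit such that, for every $j \geq 0$, the point $f^j(q)$ is not critical and is the only preimage of $f^{j+1}(q)$ in $P \cup C_f$. The set $P \cup C_f$ is a finite union of forward orbits. So only finitely many of its points share their image with another of its points, and every point has only finitely many iterated preimages in it. It follows that
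$$S = P \setminus Q$$
is finite. Let $W \subset G$ be the closed normal subgroup generated by all inertia groups over $Q$. Its fixed field is unramified outside $S$, so $G/W$ is topologically finitely generated. The next lemma is a standard use of inertia, compare \cite{JKMT,Zhu}.

\begin{lemma}\label{lemma-W}
We have $i*W \subset W$ for all $i \in X$. If $P$ is infinite, then $W \neq 1$.
\end{lemma}

\begin{proof}
Let $I$ be the inertia group of a place over $q \in Q$. Transport this place to $\iota_i(\Omega)$ and extend it to $\Omega$. We obtain a place over $f(q) \in Q$ with $z_i = q$. Its inertia group $I'$ fixes $V_1$, because $f(q)$ is not a critical value, and $\varphi_i(I') = I$. For $j \neq i$ we have $z_j \notin P$, so $\varphi_j(I')=1$. Thus $i*I = I' \subset W$. If $P$ is infinite, then $Q \neq \emptyset$, and $I \neq 1$ since $q \in P$.
\end{proof}

\section{The asymptotic discriminant for exceptional maps}\label{sec-exc}

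Let $\cE$ be the set of points with finite backward orbit under $f \in \mC(x)$. It is completely invariant and has at most two points. We use two classical facts, see \cite[Section 9]{DH} and \cite[Sections 3 and 4]{Milnor}.
\begin{enumerate}
\item[(E1)] A post-critically finite map $f$ is exceptional if and only if there is a function $\nu: \mP^1(\mC) \setminus \cE \to \{1,2,\ldots\}$, equal to $1$ outside $P$, with $\nu(f(z)) = \nu(z) \deg_z f$ for all $z$.
\item[(E2)] If $f$ is exceptional, then $\mP^1(\mC) \setminus \cE = \mC/\Lambda$ for a discrete group $\Lambda$ of orientation-preserving isometries, and $f$ is induced by an affine map $A(z) = az+b$ with $|a|>1$ and $A\Lambda A^{-1} \subset \Lambda$. The translations in $\Lambda$ form a subgroup $\Lambda_0 \neq 0$, and $\Lambda/\Lambda_0$ is cyclic of order $1,2,3,4$ or $6$.
\end{enumerate}

\begin{prop}\label{prop-exc}
If $f$ is exceptional, then the conclusions of Theorem \ref{thm-main}(1) hold, and $|G:\St_G(n)| \leq 6d^n$.
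\end{prop}

\begin{proof}
Put $\Lambda^{(n)} = A^n \Lambda A^{-n}$. The covering $f^n$ is isomorphic to $\mC/\Lambda^{(n)} \to \mC/\Lambda$, so $V_n = \Lambda/\Lambda^{(n)}$ and $G$ is the closure of the image of $\Lambda$. In particular $G$ is virtually abelian. The group $\Lambda^{(n)} \cap \Lambda_0 = a^n\Lambda_0$ is normal in $\Lambda$, so it acts trivially on $V_n$. Its index is at most $6d^n$.

Suppose that $|a|^{n-k}>2$, and that $\lambda \in \Lambda$, with linear part $\varepsilon$, fixes every vertex in $\Lambda^{(k)}/\Lambda^{(n)}$. Then $\Lambda^{(n)}$ contains $\lambda$ and its commutators with all translations in $a^k\Lambda_0$. Hence $(\varepsilon-1)a^{k-n}\Lambda_0 \subset \Lambda_0$. Since $|(\varepsilon-1)a^{k-n}|<1$ and $\Lambda_0$ is discrete, $\varepsilon = 1$. So $\lambda \in a^n\Lambda_0$, and $\lambda$ is trivial on $V_n$.

Letting $n \to \infty$ and using transitivity, we see that an element of $G$ which is trivial on some subtree $vT$ is the identity. Taking $k=0$, we see that the discriminant group is $\varprojlim \Lambda^{(n)}/a^n\Lambda_0 \cong \Lambda/\Lambda_0$.

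Finally, let $g \in \cG$ be trivial on $vT$. Then $g|_v$ is trivial on $T$, so by \eqref{eq-coset} $g$ acts on $T$ as an element of $G$. Therefore $g$ acts trivially, and $\Ga$ is quasi-analytic as well.
\end{proof}

\section{Genus growth and independent subtrees}\label{sec-genus}

In this section $f \in \mC(x)$ is not exceptional. For $\xi \in \cP_d$ we denote by $\xi_k$ the vertex of $\xi$ in $V_k$.

\subsection{Genus growth}
Let $\xi,\eta \in \cP_d$ with $\xi_1 \neq \eta_1$. Put $x_k = x_{\xi_k}$, $y_k = x_{\eta_k}$ and $F_k = \mC(x_k,y_k)$. Then $F_k$ is the function field of an irreducible component $Y_k \subset \mP^1 \times \mP^1$ of the curve $f^k(x) = f^k(y)$. Let $\fg_k$ be the genus of $F_k$, and let $D_k = [F_k:\mC(x_k)] = [F_k:\mC(y_k)]$.

\begin{prop}\label{prop-genus}
We have $\fg_k/D_k \to \infty$ as $k \to \infty$.
\end{prop}

\begin{proof}
We assume the contrary and show that $f$ is exceptional.

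\smallskip
\emph{Step 1: equality of local degrees.} We claim that for all $k$,
\begin{align}\label{eq-star} \deg_a f^k = \deg_b f^k \quad \textrm{whenever } (a,b) \in Y_k \textrm{ and } a,b \notin P. \end{align}
Otherwise a place $c$ of $F_k$ centered at $(a,b)$ is ramified over $\mC(x_k)$ or over $\mC(y_k)$, say over $\mC(x_k)$. As $a,b \notin P$, the map $f^j$ is unramified over $a$ and $b$, and so $F_{k+j}/F_k$ is unramified over $c$. Hence there are $[F_{k+j}:F_k] = d^jD_{k+j}/D_k$ places above $c$, each ramified over $\mC(x_{k+j})$. The Riemann--Hurwitz formula gives
$$2\fg_{k+j}-2 \geq D_{k+j}\left(d^j/D_k - 2\right) \quad \textrm{for all } j \geq 0,$$
contrary to our assumption.

We restate \eqref{eq-star} in terms of paths. Fix $p \in \mP^1(\mC)$ and a place of $\Omega$ over $p$. Each $\zeta \in \cP_d$ gives a backward orbit $(z_{\zeta_k})_{k \geq 0}$ of $p$, and every backward orbit arises in this way. Call $\zeta$ \emph{regular} if $a = z_{\zeta_k} \notin P$ for some $k$, and in that case put $e(\zeta) = \deg_a f^k$. This number does not depend on the choice of such $k$. The regular paths form an open set, on which $e$ is locally constant. The backward orbit of a path which is not regular consists of periodic points. For $h \in G$ we have $(z_{h\xi_k},z_{h\eta_k}) \in Y_k$, so
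\begin{align}\label{eq-e} e(h\xi) = e(h\eta) \quad \textrm{whenever } h\xi \textrm{ and } h\eta \textrm{ are regular}. \end{align}
Since $G$ is compact and transitive on $\cP_d$, the maps $h \mapsto h\xi$ and $h \mapsto h\eta$ are open and surjective.

\smallskip
\emph{Step 2: $P$ is finite.} Otherwise take $q \in Q$ and $p = f(q)$. Choose $h$ such that the backward orbit of $h\xi$ passes through $q$ and then through a critical point. As $p$ is not periodic, all paths are regular, and $e(h\xi)>1$. Since $q$ is not critical, $z_{h\eta_1} \neq q$. Hence $z_{h\eta_1} \notin P \cup C_f$ and $e(h\eta)=1$, contradicting \eqref{eq-e}.

\smallskip
\emph{Step 3: every periodic critical point lies in $\cE$.} Suppose that $p \notin \cE$ is a periodic critical point. Passing to an iterate of $f$ changes neither $P$ nor $G$, and preserves \eqref{eq-e}. So in this step we may assume that $f(p)=p$, with $2 \leq m = \deg_p f < d$. A path $\zeta$ is then regular unless $z_{\zeta_k}=p$ for all $k$, so the regular paths are dense.

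On the infinite set $O = \bigcup_k f^{-k}(p)$ define $\theta(a) = m^{-k}\deg_a f^k$, for any $k$ with $f^k(a)=p$. The orbit of $a$ visits each critical point at most once before it reaches $p$. So if it first reaches $p$ at time $j$, then $0<\theta(a) \leq m^{-j}\prod_{c \in C_f} \deg_c f$. Thus the sets $O_s = \theta^{-1}(s)$ are finite, and $\theta$ takes infinitely many values $s < \min_{P \cap O} \theta$. Call these values \emph{small}. We claim that if $s$ is small and $f^k(O_s) = \{p\}$, then
\begin{align}\label{eq-Os} z_{h\xi_k} \in O_s \iff z_{h\eta_k} \in O_s \quad \textrm{for all } h \in G. \end{align}
Indeed, let $a = z_{h\xi_k} \in O_s$ and $b = z_{h\eta_k}$. Changing $h$ within $h\St_G(k)$, we may assume that $h\eta$ is regular. Since $a \notin P$, the path $h\xi$ is regular, and
$$m^k\theta(b) = \deg_b f^k \leq e(h\eta) = e(h\xi) = m^ks.$$
As $s$ is small, $b \notin P$. So the inequality is an equality, and $b \in O_s$. The converse is symmetric.

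Let $U \subset G$ be generated by $G_{\xi_k}$ and an element which maps $\xi_k$ to $\eta_k$. By L\"uroth's theorem its fixed field is $\mC(\beta(x_k))$ for a rational function $\beta$, and
$$\deg \beta = |U\xi_k| \geq |G_{\xi_k}\eta_k| = D_k.$$
For $g \in G$, the solutions of $\beta(x) = \beta(x_{g\xi_k})$ are the $x_v$ with $v \in gU\xi_k$. So the fibre of $\beta$ through $z_{g\xi_k}$ is $\{z_v \mid v \in gU\xi_k\}$. The graph on $U\xi_k$ with edges $\{h\xi_k,h\eta_k\}$, $h \in U$, is connected, because the generators of $U$ preserve the component of $\xi_k$. By \eqref{eq-Os}, $O_s$ is therefore a union of fibres of $\beta$.

Fix three small values $s_1,s_2,s_3$, and let $D = |O_{s_1}|+|O_{s_2}|+|O_{s_3}|$. By the Riemann--Hurwitz formula, three distinct fibres of $\beta$ contain at least $\deg\beta+2$ points. Hence $D_k \leq D$ for all large $k$.

Now let $Z$ be a finite union of sets $O_s$ with $s$ small, such that $|Z|>2D^2$. By \eqref{eq-Os}, for all large $k$ the set $Y_k \cap (Z \times Z)$ has at least $|Z|$ points. This set is the same for two large indices $k<k'$. Distinct irreducible curves of bidegrees at most $(D,D)$ meet in at most $2D^2$ points, so $Y_k = Y_{k'}$. Then $f^k(x_{k'}) = f^k(y_{k'})$, that is, $\xi_{k'-k} = \eta_{k'-k}$. This contradicts $\xi_1 \neq \eta_1$.

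\smallskip
\emph{Step 4: the other cycles.} Let $p \in P \setminus \cE$ be periodic. By Step 3 its cycle contains no critical point, so exactly one path $\zeta$ is not regular. Choose $h$ with $h\xi = \zeta$. Then $h\eta$ is regular, so $e(h'\eta)$ is constant for $h'$ near $h$. By \eqref{eq-e}, for some $k$ the function $e$ is constant on the regular paths through $\zeta_k$. We may take $k$ to be a multiple of the period, so that $z_{\zeta_k}=p$ and $\deg_p f^k = 1$. It follows that $\deg_a f^n$ has the same value for all $a \notin P$ and $n \geq 0$ with $f^n(a)=p$.

\smallskip
\emph{Step 5: conclusion.} For $z \notin \cE$, consider the non-empty set of numbers $\deg_a f^n$ with $a \notin P$, $n \geq 0$ and $f^n(a) = z$. If $z \notin P$, this set is $\{1\}$. If $z \in P$, then an iterate of $f$ maps $z$ to a point $p$ as in Step 4, and again the set has a single element. Call this element $\nu(z)$. The chain rule gives $\nu(f(z)) = \nu(z)\deg_z f$, so $f$ is exceptional by (E1).
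\end{proof}

\subsection{Independence}
We use the Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti}. It states that if a function field $E$ over $\mC$ is the compositum of subfields $E_1,E_2$, with $n_i = [E:E_i]$, then the genera satisfy $\fg(E) \leq n_1\fg(E_1)+n_2\fg(E_2)+(n_1-1)(n_2-1)$. Equivalently,
\begin{align}\label{eq-CS} 2\fg(E)-2 \leq n_1(2\fg(E_1)-2)+n_2(2\fg(E_2)-2)+2n_1n_2. \end{align}
The next lemma was suggested by Nori's weak Lefschetz theorem \cite{Nori}, which bounds the index of the fundamental group of a sufficiently positive curve in that of a surface.

\begin{lemma}\label{lemma-CS}
Suppose that $\fg_k-1 > D_k|S|$. Let $E_1/\mC(x_k)$ and $E_2/\mC(y_k)$ be finite Galois extensions, unramified outside $S$, with groups $A_1$ and $A_2$. Then $\Gal(E_1E_2/F_k)$ has index at most $D_k^2$ in $A_1 \times A_2$.
\end{lemma}

\begin{proof}
Put $E = E_1E_2$ and $r = [E:F_k]$, so that $n_i = rD_k/|A_i|$. By the Riemann--Hurwitz formula, $2\fg(E_i)-2 \leq |A_i||S|$ and $2\fg(E)-2 \geq r(2\fg_k-2)$. Substituting in \eqref{eq-CS} and dividing by $2r$, we get
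$$1 \leq \fg_k-1-D_k|S| \leq \frac{rD_k^2}{|A_1||A_2|}. \qedhere$$
\end{proof}

For a recurrent group $\Gamma$ and vertices $v,w$ on the same level, put
$$\Gamma(v,w) = \{g|_w \mid g \in \Gamma_v \cap \Gamma_w, \ g|_v = 1\}.$$

\begin{defn}\label{defn-indep}
A recurrent group $\Gamma$ has \emph{\bf independent subtrees} if there is $k_0 \geq 1$ such that, for all $v,w \in V_{k_0}$ with distinct first letters, the closure of $\Gamma(v,w)$ is open in the closure of $\Gamma$.
\end{defn}

\begin{prop}\label{prop-indep}
If $f$ is not exceptional, then $G$ has independent subtrees. If $f$ is also post-critically finite, then so does $\IMG(f)$.
\end{prop}

\begin{proof}
Let $\Gamma$ be either group. For words $v',w'$ of equal length, $\Gamma(vv',ww')$ contains $\varphi_{w'}(\Gamma(v,w) \cap \Gamma_{w'})$. So the property of having open closure passes from $(v,w)$ to $(vv',ww')$. The set of pairs $(\xi,\eta)$ with $\xi_1 \neq \eta_1$ is compact. It therefore suffices to find, for each such pair, one $k$ for which $\Gamma(\xi_k,\eta_k)$ has open closure. By Proposition \ref{prop-genus} we can choose $k$ as in Lemma \ref{lemma-CS}. Put $v = \xi_k$, $w = \eta_k$ and $D = D_k$.

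Let $\Gamma = G$, and let $J$ be the image of $(\varphi_v,\varphi_w): G_v \cap G_w \to G \times G$. It is closed, and it contains $W \times W$ by Lemma \ref{lemma-W}. Let $N \supset W$ be an open normal subgroup of $G$, with fixed field $E$. By Lemma \ref{lemma-CS} for $\iota_v(E)$ and $\iota_w(E)$, the image of $J$ in $G/N \times G/N$ has index at most $D^2$. Hence $J$ has index at most $D^2$, and $G(v,w) = \{g \mid (1,g) \in J\}$ is open.

Let $\Gamma = \IMG(f)$, so that $S = P$. Fix $n$, let $N$ be the kernel of the action of $\Pi$ on $V_n$, and put $\Pi' = \Pi_v \cap \Pi_w$. The group $\psi_v(\Pi' \cap \psi_w^{-1}(N))$ has finite index in $\Pi$, so it contains a normal subgroup $N'$ of finite index. Apply Lemma \ref{lemma-CS} to the images under $\iota_v$ and $\iota_w$ of the subfields of $\widetilde\Omega$ fixed by $N'$ and $N$ respectively. It shows that the image $J$ of $(\psi_v,\psi_w): \Pi' \to \Pi/N' \times \Pi/N$ has index at most $D^2$.

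Let $(1,a) \in J$ be the image of $\alpha \in \Pi'$. Then $\psi_v(\alpha) \in N'$, so $\psi_v(\alpha) = \psi_v(\alpha')$ for some $\alpha' \in \Pi'$ with $\psi_w(\alpha') \in N$. Thus $\psi_v(\alpha\alpha'^{-1})=1$ and $\psi_w(\alpha\alpha'^{-1})$ represents $a$. So the image of $\Gamma(v,w)$ in $\Pi/N = G/\St_G(n)$ has index at most $D^2$. As $n$ is arbitrary, $\Gamma(v,w)$ has open closure.
\end{proof}

\section{Rigid stabilizers in groups with independent subtrees}\label{sec-rigid}

In Sections \ref{subsec-normal} and \ref{subsec-rigid}, $\Gamma$ is any recurrent group with independent subtrees, $G$ is its closure, and $k_0$ is as in Definition \ref{defn-indep}. We write $\gamma_j$ for the terms of the lower central series.

\subsection{Normal subgroups}\label{subsec-normal}
The \emph{depth} $\delta(N)$ of a subgroup $N \neq 1$ is the least $n$ such that $N$ acts non-trivially on $V_n$. It depends only on the closure $\overline{N}$. For a normal subgroup $N$ of $\Gamma$, put
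$$N^{[k]} = \varphi_v(N \cap \Gamma_v), \quad v \in V_k.$$
By recurrence, $\Gamma$ contains an element which maps $v$ to a given vertex of $V_k$ and has a given section at $v$. So $N^{[k]}$ is independent of $v$ and is normal in $\Gamma$. We have $(N^{[k]})^{[j]} = N^{[k+j]}$, and the index of the closure of $N^{[k]}$ in $G$ does not increase with $k$.

The next lemma uses a familiar commutator argument. A version of it is applied to level stabilizers of iterated monodromy groups in \cite{FR}, see also \cite{Radi2}.

\begin{lemma}\label{lemma-project}
Let $N \neq 1$ be normal in $\Gamma$. Then $N^{[\delta(N)-1+k_0]}$ contains $\Gamma(v,w)$ for some $v,w \in V_{k_0}$ with distinct first letters. Consequently there is a constant $B$, independent of $N$, such that the closure of $N^{[k]}$ has index at most $B$ in $G$ for all $k \geq \delta(N)+k_0$.
\end{lemma}

\begin{proof}
Some $h \in N' = N^{[\delta(N)-1]}$ moves the first letter of some $w \in V_{k_0}$. Put $v = h(w)$. If $g \in \Gamma_v \cap \Gamma_w$ and $g|_v=1$, then $h^{-1}g^{-1}h$ is trivial on $wT$. So $gh^{-1}g^{-1}h \in N'$ fixes $w$ and has section $g|_w$ there. For $B$ we take the largest index of the closures of the finitely many groups $\Gamma(v,w)$.
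\end{proof}

\begin{lemma}\label{lemma-comm}
There is a constant $C$ such that any two non-trivial normal subgroups $N_1,N_2$ of $\Gamma$ satisfy $[N_1,N_2] \neq 1$ and
$$\delta([N_1,N_2]) \leq \max\{\delta(N_1),\delta(N_2)\}+C.$$
In particular, $\gamma_j(N_1) \neq 1$ and $\delta(\gamma_j(N_1)) \leq \delta(N_1)+C\lceil \log_2 j \rceil$ for all $j \geq 1$.
\end{lemma}

\begin{proof}
We first show that $G$ has no open abelian subgroup $A$. The orbits of such a subgroup in $\cP_d$ are open, so all paths through some vertex $u$ lie in one orbit. An element of $A$ which fixes one of these paths then fixes all of them. On the other hand, for $v \in V_{k_0}$ the elements of $G$ which are trivial on $vT$ form an infinite group, by Definition \ref{defn-indep}. This group meets the open subgroup $\varphi_u(A \cap G_u)$ non-trivially. So some element of $A$ is trivial on $uvT$ but not on $uT$, a contradiction.

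By compactness, there is $n$ such that $G/\St_G(n)$ has no abelian subgroup of index at most $B^2$. Let $k = \max\{\delta(N_1),\delta(N_2)\}+k_0$. The images of $N_1^{[k]}$ and $N_2^{[k]}$ in $G/\St_G(n)$ have index at most $B$. Their intersection is non-abelian, so they do not commute. Since $[N_1,N_2]^{[k]} \supset [N_1^{[k]},N_2^{[k]}]$, we obtain $\delta([N_1,N_2]) \leq k+n$. The last statement follows because $\gamma_{2^i}(N_1)$ contains the $i$-th derived subgroup of $N_1$.
\end{proof}

\begin{prop}\label{prop-quot}
If $\Gamma = G$ is closed and $N \neq 1$ is a closed normal subgroup, then $G/N$ is virtually nilpotent.
\end{prop}

\begin{proof}
Choose $k$ such that $N^{[k]}$ is open. For $v \in V_k$, let $M_v$ be the kernel of $\varphi_v$ on $\St_G(k)$. Since $\varphi_v(N \cap \St_G(k))$ is open, so is $(N \cap \St_G(k))M_v$. Let $U$ be the intersection of these $d^k$ open subgroups. The image of $U$ in $G/N$ lies in the image of every $M_v$. The iterated commutator of all the groups $M_v$ lies in $\bigcap_v M_v = 1$. Hence $\gamma_{d^k}(U) \subset N$.
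\end{proof}

\subsection{Rigid stabilizers}\label{subsec-rigid}
For $v \in V_n$ put $R_n = \{g \in \Gamma \mid v*g \in \Gamma\}$. By recurrence, $R_n$ is independent of $v$ and normal in $\Gamma$, and $R_{n+1} \subset R_n$. The group
$$R(\Gamma) = \bigcap_{n \geq 1} R_n$$
is the largest subgroup $N$ of $\Gamma$ with $i*N \subset N$ for all $i \in X$. If $a \in R_n$ fixes $v \in V_k$ and $b \in R_k$, then $v*[a|_v,b] = [a,v*b] \in R_n$. Therefore
\begin{align}\label{eq-R} R_{n+k} \supset [R_n^{[k]},R_k]. \end{align}

\begin{lemma}\label{lemma-Rn}
We have $R_n \neq 1$ for all $n \geq 1$.
\end{lemma}

\begin{proof}
Fix $w \in V_{k_0}$ with first letter $i$, and let $v_1,\ldots,v_s$ be the vertices in $V_{k_0}$ whose first letter is not $i$. Let $M_j$ be the kernel of $\varphi_{v_j}$ on $\St_\Gamma(k_0)$. Then $\varphi_w(M_j)$ has finite index in $\Gamma(v_j,w)$. So for some $m$ the closures of all the groups $\varphi_w(M_j)$ contain $\St_\Gamma(m)$. Let $M = [M_1,\ldots,M_s] \subset \bigcap_j M_j$. The closure of $\varphi_w(M)$ contains $\gamma_s(\St_\Gamma(m))$, which is non-trivial by Lemma \ref{lemma-comm}. So $M \neq 1$. As $M$ acts trivially outside $iT$, we get $R_1 \neq 1$.

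By Lemma \ref{lemma-project}, $R_1^{[k]} \neq 1$ for large $k$, and so for all $k$. Now \eqref{eq-R} and Lemma \ref{lemma-comm} show that $R_k \neq 1$ implies $R_{k+1} \neq 1$.
\end{proof}

To see that the intersection of the $R_n$ is non-trivial, we use \eqref{eq-R} three more times. The first use shows that $\delta(R_n)$ grows slowly, the second that it is bounded, and the third produces a common subgroup.

\begin{prop}\label{prop-wrb}
If $\Gamma$ is finitely generated, then $R(\Gamma) \neq 1$. That is, $\Gamma$ is weakly regular branch.
\end{prop}

\begin{proof}
The group $G$ has only finitely many closed subgroups of index at most $B$, so they all contain $H = \St_\Gamma(m)$ for some $m$. By \eqref{eq-R} and Lemma \ref{lemma-project},
\begin{align}\label{eq-RH} \overline{R_{n+k}} \supset [H,\overline{R_k}] \quad \textrm{whenever } k \geq \delta(R_n)+k_0. \end{align}
Let $k_1 = \delta(R_1)+k_0$ and $N = H \cap R_{k_1}$. Then $N \neq 1$ by Lemma \ref{lemma-comm}. Applying \eqref{eq-RH} repeatedly with $n=1$ gives $\overline{R_{k_1+j}} \supset \gamma_{j+1}(N)$ for all $j \geq 0$. So $\delta(R_k) = O(\log k)$ by Lemma \ref{lemma-comm}.

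We can therefore fix $k$ with
$$\max\{\delta(H),\delta(R_k)\}+C \leq k-k_0.$$
If $\delta(R_n) \leq k-k_0$, then \eqref{eq-RH} and Lemma \ref{lemma-comm} give $\delta(R_{n+k}) \leq \delta([H,R_k]) \leq k-k_0$. Starting from $n=k$, we see that the non-decreasing sequence $\delta(R_n)$ is bounded. Let $\delta$ be its eventual value, and put $l = \delta-1+k_0$.

By Lemma \ref{lemma-project}, one of the finitely many groups $\Gamma(v,w)$ lies in $R_n^{[l]}$ for infinitely many $n$, and hence for all $n$. So $M = \bigcap_n R_n^{[l]}$ is a non-trivial normal subgroup of $\Gamma$. By \eqref{eq-R}, $R(\Gamma)$ contains $[M,R_l]$, which is non-trivial by Lemma \ref{lemma-comm}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-main}, Corollary \ref{cor-gap} and Theorem \ref{thm-discrete}}

\begin{proof}
Let $0,1$ be distinct letters of $X$. Suppose that a recurrent group $\Gamma$ has an element $1 \neq r \in R(\Gamma)$. For every vertex $u$, the element $(u0)*r$ is trivial on $u1T$ but not on $uT$. So a weakly regular branch group does not act locally quasi-analytically. Together with Proposition \ref{prop-exc}, this proves all the assertions about exceptional maps.

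Let $f$ be non-exceptional, and let $G = \Gg$. If $P$ is finite, then $\IMG(f)$ is weakly regular branch by Propositions \ref{prop-indep} and \ref{prop-wrb}. This proves Theorem \ref{thm-discrete}, and shows that $R(G) \supset R(\IMG(f)) \neq 1$. If $P$ is infinite, then $R(G) \supset W \neq 1$ by Lemma \ref{lemma-W}. In both cases $G$, and so also $\Ga$, is weakly regular branch, and both actions are wild.

Let $r \in R(G)$ act non-trivially on $V_l$. The products of the elements $v*r$ over the subsets of $V_n$ act in $2^{d^n}$ different ways on $V_{n+l}$. This gives positive Hausdorff dimension and Corollary \ref{cor-gap}.

Following the construction in \cite[Section 8]{Lukina}, consider the product $\prod_{n \geq 0} (0^{2n}1)*r$, which converges in $G$. It fixes the path $0^\infty$, is non-trivial on each subtree $0^{2n}1T$, and is trivial on each subtree $0^{2n+1}1T$. So it is a non-Hausdorff element. The statement about quotients follows from Propositions \ref{prop-indep} and \ref{prop-quot}.
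\end{proof}

\section{Finite type and the arithmetic iterated monodromy group}\label{sec-arith}

In this section $K$ is finitely generated over $\mQ$, the map $f$ is not exceptional, $G = \Gg$ and $R = R(G)$. The group $R$ is closed, so $G$ is regular branch if and only if $R$ is open. Since $G$ is normal in $\cG$ and $\varphi_v(\cG_v) = \cG$, the group $R$ is normal in $\cG$.

\begin{prop}\label{prop-weights}
Suppose that $G/R$ is infinite. Then:
\begin{enumerate}
\item $G$ has infinite index in $\Ga$.
\item There are a prime $\ell$, an integer $r \geq 1$ and an open normal subgroup $M$ of $G$, such that $M^{[r]} = M$ and $M$ maps continuously onto $\mZ_\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $G/R$ is topologically finitely generated because $W \subset R$, and it is virtually nilpotent by Theorem \ref{thm-main}. Choose $m$ such that $N/R$ is nilpotent, where $N = \St_G(m)R$. Only primes up to $d$ divide the order of $N/R$, so for some $\ell$ its Sylow $\ell$-subgroup is infinite. This is a finitely generated nilpotent pro-$\ell$ group. Let $\fa \neq 0$ be its Lie algebra over $\mQ_\ell$. The group $\cG$ acts on $\fa$ by conjugation, through $\Ga$, and $N$ acts trivially on $\fa^{ab} = \fa/[\fa,\fa] \neq 0$.

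\smallskip
\emph{Weights.} Let $Y$ be the smooth projective curve whose function field is the fixed field of $N$, and let $Y^\circ$ be the complement of the points over $S$. Then $\fa^{ab}$ is a quotient of the \'etale homology $H_1(Y^\circ,\mQ_\ell)$. Neither conclusion is affected by a finite extension of $K$. So we may assume that $Y \to \mP^1$ and the points over $S$ are defined over $K$.

Let $\Phi \in \Gal(\overline{K}/K)$ be a Frobenius element at a closed point of a model of $K$, at which $Y$ has good reduction and the residue field has order $q$ prime to $\ell$. By Weil's theorem \cite{Weil}, the eigenvalues of $\Phi$ on $H_1(Y,\mQ_\ell)$ are algebraic numbers whose complex absolute values are all $q^{1/2}$. On the kernel of $H_1(Y^\circ,\mQ_\ell) \to H_1(Y,\mQ_\ell)$, which is spanned by inertia, $\Phi$ acts as multiplication by $q$.

Say that a $\cG$-module has \emph{weight} $i$ if, for every $j \geq 1$ and every $g \in \cG$ which restricts to $\Phi^j$, the eigenvalues of $g$ are algebraic with all complex absolute values $q^{ij/2}$. As $G/N$ is finite, two such elements $g,g'$ satisfy $g^e \equiv g'^e$ modulo $N$ for some $e \geq 1$. So the $\cG$-submodule of $\fa^{ab}$ spanned by inertia has weight $2$, and the quotient by it has weight $1$. In particular $\Ga$ acts on $\fa^{ab}$ with infinite image, while $G$ acts with finite image. This proves (1).

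Let $i \in \{1,2\}$ be the least weight of a composition factor of $\fa^{ab}$. The successive quotients of the lower central series of $\fa$ are quotients of tensor powers of $\fa^{ab}$. So every composition factor of $[\fa,\fa]$ has a weight, which is at least $2i$.

\smallskip
\emph{Sections.} Fix $k \geq 1$ and $v \in V_k$. Taking all sections on level $k$ gives a homomorphism
$$\sigma: \St_G(k+m) \to (N/R)^{V_k}.$$
Its kernel lies in $\prod_{u \in V_k} u*R \subset R$. So the image of $\sigma$ maps onto the open subgroup $\St_G(k+m)R/R$ of $N/R$. These maps are $\cG$-equivariant, where $\cG$ acts on $(N/R)^{V_k}$ by permuting the factors and conjugating by sections. Passing to Lie algebras, we see that $\fa$ is a subquotient of ${\rm Ind}_{\cG_v}^{\cG}(\fa \circ \varphi_v)$.

Let $A$ be a composition factor of $\fa^{ab}$ of weight $i$. Then $A$ is a subquotient of $I = {\rm Ind}_{\cG_v}^{\cG}(A' \circ \varphi_v)$ for some composition factor $A'$ of $\fa$. The module $I$ has the same weight as $A'$, because some power of any $g \in \cG$ fixes $V_k$, and the sections of this power agree with it on $\overline{K}$. So $A'$ has weight $i$, and hence it is a composition factor of $\fa^{ab}$.

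It follows that $G$ acts on $I$ through a finite group, and so semisimply. Since $N$ is trivial on $A$, the $G$-submodule of $N$-fixed vectors in $I$ is non-zero. By transitivity on $V_k$, it contains a vector with non-zero component at $v$. This component is a vector in $A'$ fixed by $N^{[k]}$. By semisimplicity again, there is a non-zero linear form on $\fa^{ab}$ which is invariant under $N^{[k]}$.

This form gives a non-trivial continuous homomorphism $\lambda: N \to \mQ_\ell$, invariant under conjugation by $NN^{[k]}$. Composing $\lambda$ with the transfer, we get a homomorphism $NN^{[k]} \to \mQ_\ell$ whose restriction to $N$ is $|NN^{[k]}:N|\,\lambda$. It is non-trivial on the open subgroup $N^{[k]}$. Thus $N^{[k]}$ maps onto $\mZ_\ell$ for every $k \geq 1$.

Every $N^{[k]}$ contains $R$ and has index at most $|G:N|$. There are only finitely many such open subgroups, so $N^{[k+r]} = N^{[k]}$ for some $k,r \geq 1$. Then $M = N^{[k]}$ satisfies (2).
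\end{proof}

In the proof of part (2) below, the subgroup $M$ gives a lift of an iterate of $f$ to a Galois cover. This correspondence is due to Adams, see the account of dynamical pullbacks in \cite{Radi2}.

\begin{proof}[Proof of Theorem \ref{thm-branch}]
(1) If $G$ is not regular branch, then it has infinite index in $\Ga$ by Proposition \ref{prop-weights}. For completeness we also prove the converse, which is in \cite{FA}. Suppose that $R \supset \St_G(m)$. Then $G$ consists of all automorphisms of $T$ each of whose sections acts on $V_{m+1}$ as some element of $G$, see \cite[Section 7]{Gri} or \cite[Lemma 2.1]{Zhu}. By \eqref{eq-coset}, every element of $\Ga$ which is trivial on $V_{m+1}$ has this property. So $G$ is open in $\Ga$.

(2) Suppose that $G/R$ is infinite, and let $M$ and $r$ be as in Proposition \ref{prop-weights}. Let $E$ be the fixed field of $M$, and let $\pi: Y \to \mP^1$ be the corresponding cover. Let $v \in V_n$, where $n$ is a positive multiple of $r$. Then $M \cap G_v \subset \varphi_v^{-1}(M)$. The index of the first group in $G_v$ is at most $|G:M|$, and that of the second is exactly $|G:M|$, so they are equal. Thus $E(x_v) = \iota_v(E)$. The extension $E(x_v)/E$ therefore corresponds to a morphism $h_v: Y \to Y$ of degree $d^n$ with $\pi \circ h_v = f^n \circ \pi$. In particular $Y$ has genus at most $1$.

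Let $Z \subset Y$ be the preimage of the set of periodic critical points of $f$. By hypothesis $h_v^{-1}(Z) = Z$. An orbit which ends at a point $p \notin \pi(Z)$ passes through each critical point at most once. So the local degrees of the iterates over $p$ are bounded, and the inertia groups over $p$ are finite. The $\mZ_\ell$-extension of $E$ given by Proposition \ref{prop-weights} is therefore unramified outside $Z$, and $Y \setminus Z$ is not simply connected.

So either $Y$ has genus $1$, or $Y = \mP^1$ and $|Z| \geq 2$. In the first case $h_v$ is unramified. In the second case $h_v$ has a completely invariant finite set with at least two points, so it is conjugate to a power map. In both cases $E(x_v)/E$ is abelian. These extensions generate $\Omega$, so $M$ is abelian. This contradicts Lemma \ref{lemma-comm}.
\end{proof}

\section{Wild actions and fixed points}\label{sec-fpp}

The \emph{fixed-point proportion} of a closed subgroup of $Aut(T)$ is the Haar measure of the set of its elements which fix a point of $\cP_d$. Conjecture 7 of \cite{FR}, as restated in \cite{Radi2}, predicts that it vanishes for $\Gg$ when $f$ is not exceptional. The restatement has an additional martingale hypothesis, which always holds in prime degree. Under that hypothesis Radi \cite{Radi2} proved the vanishing for maps which are not dynamical pullbacks. The following example shows that this restriction is needed.

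\begin{ex}\label{ex-fpp}
{\rm
Consider the cubic map
$$f(x) = x\left(\frac{3x+9}{3x+1}\right)^2 = 9+\frac{9(x-1)^3}{(3x+1)^2}.$$
Since $f(x)>x$ for $x>0$, the critical point $1$ has infinite orbit. So $f$ is not exceptional, and the action of $G = \Gg$ is wild.

The map $f$ has simple ramification over $0$ and $\infty$, total ramification over $9$, and no other ramification. Hence the Galois group of $f(x)=t$ over $\mC(t)$ is $S_3$, with quadratic subfield $\mC(\sqrt{t})$. As $f(x)/x$ is a square, $t/x_v$ is a square in $\mC(x_v)$ for every vertex $v$.

Let $g \in G$ satisfy $g(\sqrt{t}) = -\sqrt{t}$. If $g$ fixes $v$, then $g(\sqrt{x_v}) = -\sqrt{x_v}$. So $g$ acts on the three children of $v$ as a transposition, and fixes one of them. By induction $g$ fixes an infinite path. These elements form a coset of a subgroup of index $2$, so the fixed-point proportion of $\Gg$ is at least $1/2$.
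}
\end{ex}

\end{document}
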